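\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\se}{\mathsf e}
\newcommand{\mo}{\mathsf p}
\newcommand{\st}{\mathsf s}
\newcommand{\sn}{\mathsf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Soliton resolution near multi-solitons]{Soliton resolution near multi-solitons\\ for focusing Klein-Gordon in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}

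\begin{abstract}
We study the focusing Klein-Gordon equation on the line with a power $p>3$. We prove that a solution which stays close in the energy space to the set of sums of $N$ distant solitons resolves into $N$ solitons: the velocities converge, the distances diverge, and the remainder tends to zero near each soliton. No parity or spatial decay is assumed, and the signs and velocities are arbitrary. In particular, solitons of equal velocity, which may attract each other and trap radiation, are included. For the nonlinearity $|u|^p$, hence for the quartic equation, and for $|u|^{p-1}u$ with $p>5$, the remainder tends to zero uniformly on the whole line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}
This paper is about real finite energy solutions of
\begin{equation}\label{nlkg}
\partial_t^2u-\partial_x^2u+u=f(u),\qquad f(u)=|u|^p\quad\text{or}\quad f(u)=|u|^{p-1}u,\qquad p>3 .
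\end{equation}
The model case is $f(u)=u^4$. The static soliton is
$Q(x)=\big(\frac{p+1}2\big)^{\frac1{p-1}}\operatorname{sech}^{\frac2{p-1}}\big(\frac{p-1}2x\big)$.
Its boosts and translates are
\[
Q_{v,y}(x)=Q(\gamma(x-y)),\qquad \bQ_{v,y}=(Q_{v,y},-v\partial_xQ_{v,y}),\qquad \gamma=\gamma(v)=(1-v^2)^{-1/2}.
\]
They have energy $M\gamma$ and momentum $M\gamma v$, where $M=\|Q'\|_{L^2}^2$. For $N\ge1$, $0<\bar v<1$ and $L>0$, let
\[
\mathcal M(N,\bar v,L)=\Big\{\sum_{j=1}^N\sigma_j\bQ_{v_j,y_j}:\ |v_j|\le\bar v,\ \ y_{j+1}-y_j\ge L\Big\}.
\]
Here $\sigma_j=\pm1$ if $f$ is odd, and $\sigma_j=1$ if $f$ is even. We ask what happens to a solution which remains near this set. The soliton resolution conjecture predicts that the solitons separate and that the remainder disperses.

\subsection{Solitons, multi-solitons and some literature}
Each soliton has one unstable direction, so stability can only be conditional \cite{BJ}. For $p>5$, Krieger, Nakanishi and Schlag \cite{KNS} proved that even solutions trapped by $Q$ scatter to it. For lower powers, Kowalczyk, Martel and Mu\~noz obtained the following by virial estimates.

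\begin{theorem}[\cite{KMM}]\label{thmKMM}
Let $f(u)=|u|^{p-1}u$ with $p>3$. An even solution which stays sufficiently close to $(Q,0)$ in $H^1\times L^2$ for all $t\ge0$ converges to $(Q,0)$ in $H^1\times L^2$ of every bounded interval.
\end{theorem}

For $f(u)=u^4$, Kairzhan and Pusateri \cite{KP} proved decay on the whole line, with sharp rates, for even data in a weighted space. They also raised the question of moving solitons. Powers $p\le3$ are studied in \cite{LiLu,LS,PP}, again for even solutions, and a quartic model with an internal mode is treated in \cite{CDKP}. For a single kink, local asymptotic stability without symmetry is known under spectral conditions \cite{KMMV,CLY}.

Much less is known for $N\ge2$. Solutions without radiation were constructed by C\^ote and Mu\~noz \cite{CMu} for distinct velocities, and by Aryan \cite{Ar} for two solitons at logarithmic distance. Clusters of kinks without radiation are classified in \cite{JKL,JL}. Yuan \cite{Yu} proved conditional orbital stability for distinct velocities when the nonlinearity is defocusing near $u=0$, which excludes \eqref{nlkg}. With damping, soliton resolution holds in full \cite{CMY}.

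The closest result to ours is due to Chen and Jendrej \cite{CJ}. For the cubic equation in three dimensions, they show that a solution which stays near a multi-soliton scatters to the multi-soliton family. They assume that the solitons separate linearly in time, and their proof rests on Strichartz estimates. We know of no asymptotic stability theorem for multi-solitons of \eqref{nlkg}, nor of one for an undamped non-integrable Klein-Gordon equation which allows both radiation and equal velocities.

\subsection{Main results}

\begin{theorem}\label{thmA}
Let $p>3$, $N\ge1$ and $0<\bar v<1$. There is $\delta>0$ with the following property. Let $(u,u_t)\in C([0,\infty);H^1\times L^2)$ solve \eqref{nlkg}, and suppose that
\begin{equation}\label{hyp}
\dist_{H^1\times L^2}\big((u,u_t)(t),\,\mathcal M(N,\bar v,1/\delta)\big)<\delta\qquad\text{for all }t\ge0 .
\end{equation}
Then there are signs $\sigma_j$ and $C^1$ functions $v_j,y_j$ such that
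\begin{equation}\label{dec}
(u,u_t)(t)=\sum_{j=1}^N\sigma_j\bQ_{v_j(t),y_j(t)}+\eps(t),\qquad\|\eps(t)\|_{H^1\times L^2}\lesssim\delta,
\end{equation}
and the following holds as $t\to\infty$.
\begin{enumerate}
\item The functions $v_j$ and $\dot y_j$ converge to a limit $v_j^+\in(-1,1)$, and $y_{j+1}-y_j\to\infty$.
\item For every $L>0$, the norm of $\eps(t)$ in $(H^1\times L^2)(|x-y_j(t)|<L)$ tends to zero.
\item This norm belongs to $L^r(0,\infty)$ for all $r>2$. It belongs to $L^2(0,\infty)$ if $v_j^+\ne v_i^+$ for all $i\neq j$.
\end{enumerate}
\end{theorem}

The next two theorems require
\begin{equation}\label{H2}
f(u)=|u|^p\ \text{ with } p>3,\qquad\text{or}\qquad f(u)=|u|^{p-1}u\ \text{ with }p>5 .
\end{equation}

\begin{theorem}\label{thmB}
Assume \eqref{H2}. If $\delta$ is small enough, every solution as in Theorem \ref{thmA} satisfies
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^N\sigma_jQ_{v_j^+,\,y_j(t)}\Big\|_{L^\infty(\R)}=0 .
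\]
\end{theorem}

For distinct velocities, \eqref{hyp} can be achieved by adjusting $N$ parameters. Let $\mathbf Y^+_{v,y}$ be the unstable mode of $\bQ_{v,y}$; see Section \ref{seclin}.

\begin{theorem}\label{thmC}
Assume \eqref{H2}, and fix signs $\sigma_j$ and velocities $-1<v_1^0<\dots<v_N^0<1$. For every small $\eta>0$ there is $\eta_0>0$ such that the following holds. If $y^0_{j+1}-y^0_j\ge1/\eta_0$ and $\|\eps^0\|_{H^1\times L^2}\le\eta_0$, then for some $\alpha\in\R^N$ with $|\alpha|\lesssim\eta$ the solution with data
\[
\sum_j\big(\sigma_j\bQ_{v_j^0,y_j^0}+\alpha_j\mathbf Y^+_{v_j^0,y_j^0}\big)+\eps^0
\]
is global. It satisfies the conclusions of Theorems \ref{thmA} and \ref{thmB}, with $\|\eps(t)\|_{H^1\times L^2}+|v(t)-v^0|\lesssim\eta$.
\end{theorem}

\begin{remark}[About equal velocities]
Hypothesis \eqref{hyp} does not require the velocities to be distinct, ordered, or nearly constant. Solitons of the same sign attract each other, while radiation of low frequency is almost totally reflected between them and pushes them apart. These forces could conceivably balance and produce a bound state. Theorem \ref{thmA} excludes this.
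\end{remark}

\begin{remark}[One soliton]
For $N=1$, Theorem \ref{thmA} is Theorem \ref{thmKMM} without parity. Theorem \ref{thmB} then gives the convergence on the whole line of \cite{KP} without parity or weights, but also without a rate.
\end{remark}

\begin{remark}[What is not proved]
We do not claim that $\eps$ scatters to a free wave, or that $y_j(t)-v_j^+t$ converges. For odd $f$ with $3<p<5$, uniform decay would require excluding small breathers far from the solitons, which we do not attempt. For odd $f$, the endpoint $p=5$ is also left out of Theorem \ref{thmB}.
\end{remark}

\subsection{Strategy of the proof}
We fix the parameters in \eqref{dec} by symplectic orthogonality (Lemma \ref{lemmod}). Write
\[
Q_j=\sigma_jQ_{v_j,y_j},\quad \gamma_j=\gamma(v_j),\quad L_j=y_{j+1}-y_j,\quad \sn=\eps_1^2+(\partial_x\eps_1)^2+\eps_2^2 .
\]
For a large constant $A$, let $\rho$ be smooth and even, equal to $e^{-|z|/(2A)}$ for $|z|\ge1$, with $\frac12\le\rho\le1$ on $[-1,1]$. We measure the radiation near the solitons, and their interaction, by
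\begin{equation}\label{sizes}
\cN_j=\int|Q_j|^{p-1}\sn\,dx,\qquad w=\sum_j\int\rho^2(x-y_j)\,\sn\,dx,\qquad q_j=e^{-\min(\gamma_j,\gamma_{j+1})L_j}.
\end{equation}
Set $\cN=\sum\cN_j$, $q=\sum q_j$ and $a=w+q$. Finally, let
\[
\mathcal B(v)=M^2\sum_{i<j}\gamma_i\gamma_j(v_j-v_i),
\]
an interaction potential of the type used by Glimm and Bony. The main estimate is the following.

\begin{proposition}\label{propmain}
There are $b,c_0,c_1,A>0$, depending only on $N,p,\bar v$, such that the following holds under \eqref{hyp} if $\delta$ is small. Let $\delta^{-4}\le t_-<t_+\le\infty$, and suppose that $|v(t)-v(t_-)|\le c_1$ on $[t_-,t_+)$.
\begin{enumerate}
\item If $t_+<\infty$ and $|v(t_+)-v(t_-)|=c_1$, then $\mathcal B(v(t_+))\ge\mathcal B(v(t_-))+c_0c_1$.
\item If $t_+=\infty$, then $\int_{t_-}^\infty a|\log a|^{-b-1}dt<\infty$ and $v(t)$ has a limit $v^+$. If moreover $v_j^+\neq v_i^+$ for all $i\ne j$, then $\cN_j\in L^1(t_-,\infty)$.
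\end{enumerate}
\end{proposition}

The proof has three steps.

First, we show that a cluster of solitons of diameter $d$ leaks radiation. The pressure just outside the cluster is at least $(1+d)^{-b}$ times the local energy of the radiation inside. This is a linear estimate, proved for each time frequency in Section \ref{seclin}. The replacement of a second virial estimate by a resolvent type bound goes back to Cuccagna and Maeda; see \cite{CM}.

Second, we cut the chain of solitons into clusters, at gaps that are so long that the attraction across them is integrable in time. The clusters then have diameter $O(|\log a|)$. The loss $d^{-b}$ is therefore only logarithmic in $a$, whereas the nonlinear errors gain a power of $a$.

Third, the partition into clusters changes with time. The stress-energy tensor is the Hessian of a Lipschitz function $\Phi$, and pressure means convexity of $\Phi$ along timelike lines. We attach an almost convex function of time to each partition and take the maximum, so that a change of partition can only help. This device comes from $N$-body scattering, where it is due to Graf \cite{Gr}; see also Derezi\'nski \cite{De}.

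Theorem \ref{thmB} follows from the almost convexity of $\Phi$ along rays, together with a rigidity argument.

\subsection{Proof of Theorem \ref{thmA}}
Start from $t_-=\delta^{-4}$, and restart whenever $v$ has moved by $c_1$. Since $\mathcal B$ is bounded, Proposition \ref{propmain}(1) shows that there are only finitely many restarts. Hence part (2) applies from some time on. The function $a$ is Lipschitz (Lemma \ref{lemmod}), so $a\to0$, and $a\in L^r$ for all $r>1$. All the assertions now follow from \eqref{sizes} and $|\dot y_j-v_j|\lesssim a$. \qed

\subsection{Notations}
The constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $N,p,\bar v$ unless indicated by a subscript. We choose $c_0$ and $A$ first, then $c_1\ll c_0$, and $\delta$ last. Up to Section \ref{secconv}, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $t_\pm$. All soliton speeds are at most $v_*=(1+\bar v)/2$. We set
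\[
F(u)=\int_0^uf,\qquad W(u)=\tfrac12u^2-F(u),\qquad \Box=\partial_t^2-\partial_x^2,\qquad \Omega(g,h)=\int(g_1h_2-g_2h_1)\,dx .
\]
We fix an even function $\varphi\ge0$ with $\sqrt\varphi\in C_c^\infty(-1,1)$, $\varphi(0)>0$ and $\int\varphi=1$.

\section{Linear Theory}\label{seclin}

\subsection{One soliton}
Let $V=-pQ^{p-1}$ and $\mathcal L=-\partial_x^2+1+V$. Note that $|V|\lesssim e^{-2|x|}$. We use the following known facts for $p>3$ \cite{CGNT,KMM}:
\begin{itemize}
\item the spectrum of $\mathcal L$ below $1$ consists of two simple eigenvalues, $-\nu_0^2$ and $0$, with eigenfunctions $Y$ and $Q'$;
\item the equation $\mathcal Lh=h$ has no nonzero bounded solution.
\end{itemize}
We denote by $\mathbf Y^\pm_{v,y}$ the Cauchy data of the boosts of $e^{\pm\nu_0t}Y(x)$, centered at $y$. They are $O(e^{-|x-y|})$.

Let $E$ and $P=-\int u_tu_x$ be the energy and the momentum. Their differentials at $\bQ=\bQ_{v,y}$ are
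\begin{equation}\label{dP}
dP=\Omega(\partial_y\bQ,\cdot),\qquad dE=v\,dP .\qquad\text{Hence}\quad\Omega(\partial_y\bQ,\partial_v\bQ)=M\gamma^3 .
\end{equation}
With $(Z_1,Z_2)=\partial_v\bQ_{v,0}$, define
\[
\Theta_{\omega,v}(\gamma z)=e^{-i\omega v\gamma^2z}\,(Z_2-vZ_1'-i\omega Z_1)(z).
\]
By \eqref{dP}, $\int Q'\,\Theta_{0,v}\neq0$.

\subsection{Leakage from a cluster}
Let $s_-<s_1<\dots<s_n<s_+$ with $n\le N$, and set
\[
J=[s_-,s_+],\qquad d=s_n-s_1,\qquad L=\min(s_1-s_-,\,s_+-s_n),\qquad \mathcal V=\sum_jV(\cdot-s_j).
\]
Let $\omega\in\R$, $|v|\le v_*$ and $\lambda=\gamma^2\omega^2$. Consider a complex solution $h\in H^2(J)$ of
\[
-h''+(1+\mathcal V-\lambda)h=g .
\]
Write $\|g\|$ for the norm in $L^2(J)$, and define
\begin{gather*}
S=|h'|^2+(\lambda-1)|h|^2,\qquad \|h\|_\lambda^2=\int_J\big(|h'|^2+(1+\lambda)|h|^2\big),\\
\cN(h)=\int_J|\mathcal V|\big(|h'|^2+(1+\lambda)|h|^2\big).
\end{gather*}

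\begin{lemma}\label{lemleak}
There are $b,c,C,L_0>0$ such that, if $s_{j+1}-s_j\ge L_0$ for all $j$ and $L\ge2L_0$, then
\[
S(s_+)+S(s_-)\ge c\big(|S(s_+)|+|S(s_-)|+(1+d)^{-b}\cN(h)\big)-C(\Err_1+\Err_2),
\]
where
\[
\Err_1=|J|^4\|g\|\big(\|g\|+\|h\|_\lambda\big),\qquad
\Err_2=e^{-cL}\|h\|_\lambda^2+\mathbf 1_{\lambda\le1}\sum_j\Big|\int_Jh\,\Theta_{\omega,v}(\cdot-s_j)\Big|^2 .
\]
\end{lemma}

\begin{proof}
We have $S'=2\operatorname{Re}\big((\mathcal Vh-g)\bar h'\big)$. Integrating from a point near $s_1$ or $s_n$ gives
\begin{equation}\label{Supper}
|S(s_\pm)|\lesssim\cN(h)+\|g\|\,\|h\|_\lambda .
\end{equation}
We treat three ranges of $\lambda$. In each of them, the lemma follows from the stated bound and \eqref{Supper}.

\emph{Near the threshold.} We claim that if $\kappa_0$ and $c$ are small and $L_0$ is large, then
\[
S(s_+)+S(s_-)+\Err_1\ge c\,\cN(h)\qquad\text{for }-\kappa_0^2\le\lambda-1\le\kappa_0^2(1+d)^{-2}.
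\]
Suppose not. Then there is a sequence with $n$ fixed, $\kappa_0\to0$, $L_0\to\infty$ and $\cN(h)=1$, along which the left side has nonpositive upper limit. By \eqref{Supper} and $|J|\to\infty$, $\Err_1$ is bounded. Hence $|J|\,\|g\|_{L^1}\to0$ and $\|g\|\,\|h\|_\lambda\to0$.

Gronwall's inequality for $|h'|^2+\frac14|h|^2$ gives $|h'|^2+|h|^2\lesssim e^{|s-s_j|}$ on $J$, for each $j$. Along a subsequence, $h(s_j+\cdot)\to h_j$ in $C^1_{\rm loc}$, where $\mathcal Lh_j=h_j$. By dominated convergence in $\cN(h)$, the $h_j$ are not all zero. By dominated convergence in the formula for $S'$,
\[
S(s_+)\to|h_n'(+\infty)|^2,\qquad S(s_-)\to|h_1'(-\infty)|^2 .
\]
Both limits must vanish. Thus $h_n$ is bounded at $+\infty$ and $h_1$ is bounded at $-\infty$.

Now consider $I=(s_j+R,s_{j+1}-R)$. The operator $-\partial_s^2+(1-\lambda)_+$ obeys the maximum principle, and its Dirichlet Green function on $I$ is at most $\dist(s,\partial I)$. Therefore
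\[
\sup_I|h|\le\sup_{\partial I}|h|+\int_I\dist(s,\partial I)\Big(|g|+\big(|\mathcal V|+(\lambda-1)_+\big)|h|\Big)ds .
\]
For $R$ large and fixed, the terms with $|h|$ in the integral are absorbed. So $\sup_I|h|$ stays bounded along the sequence. It follows that every $h_j$ is bounded on $\R$, hence zero. This is a contradiction.

\emph{Above the threshold.} Let $\lambda=1+k^2$ with $k\ge\kappa_0/(1+d)$. Then $S\ge0$ and $|(\sqrt S)'|\le k^{-1}|\mathcal V|\sqrt S+|g|$. For $k\ge1$ we apply Gronwall's inequality directly. For $k<1$ we apply it outside the intervals $|s-s_j|\le\log(2/k)$, where $\int k^{-1}|\mathcal V|\lesssim1$. Inside these intervals we apply it to $|h|+|h'|$, which costs a power of $2/k$. Since $\cN(h)\lesssim(1+k^{-2})\sup_JS$, we obtain, for some $b$,
\[
\cN(h)\lesssim(1+d)^b\big(S(s_+)+\|g\|_{L^1}^2\big).
\]

\emph{Below the threshold.} Let $0\le\lambda\le1-\kappa_0^2$. The operator $\mathcal L-\lambda$ is Fredholm. It has a kernel only for $\omega=0$, and this kernel is not annihilated by $\Theta_{0,v}$. By compactness of the range of $(\omega,v)$,
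\[
\|\psi\|_{H^1}\lesssim\|(\mathcal L-\lambda)\psi\|_{L^2}+\Big|\int\psi\,\Theta_{\omega,v}\Big|,\qquad\psi\in H^2(\R).
\]
If $L_0$ is large, a partition of unity at scale $L_0$ gives the same bound with $\mathcal V$ in place of $V$ and with the $n$ translates of $\Theta_{\omega,v}$. Apply it to $\psi=\chi h$. Here $\chi=1$ on $[s_1-L_0,s_n+L_0]$, $\chi$ decays outside this interval at a small exponential rate, and $\chi$ is cut off within distance $1$ of $s_\pm$. The commutator terms are absorbed, except those coming from the last cutoff. We get $\cN(h)\lesssim\|g\|^2+\Err_2$.
\end{proof}

\section{Set-up and virial estimate}

\subsection{Conservation laws}
Let
\[
\se=\tfrac12(u_t^2+u_x^2)+W(u),\qquad\mo=-u_tu_x,\qquad\st=\tfrac12(u_t^2+u_x^2)-W(u).
\]
Then $\partial_t\se+\partial_x\mo=0$ and $\partial_t\mo+\partial_x\st=0$. Hence there is a globally Lipschitz function $\Phi$ with
\[
\Phi_x=\int_{-\infty}^x\se,\qquad\Phi_t=-\int_{-\infty}^x\mo,\qquad\Phi_{tt}=\st .
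\]
The pressure seen at velocity $c$ is
\begin{equation}\label{Sc}
S_c(u)=\st-2c\mo+c^2\se=(u_x+cu_t)^2+(1-c^2)\Lambda(u),\qquad\Lambda(u)=\tfrac12(u_t^2-u_x^2)-W(u).
\end{equation}
It satisfies
\begin{equation}\label{flux}
(\partial_t+c\partial_x)^2\Phi=S_c,\qquad\frac d{dt}\int\psi(x-ct)(\mo-c\se)\,dx=\int\psi'(x-ct)S_c\,dx .
\end{equation}
For a soliton of velocity $v$ we have $\se=(\partial_xQ_{v,y})^2$, $\mo=v\se$ and $S_c=(c-v)^2\se\ge0$.

\subsection{Modulation}
Let $\bQ_j=\sigma_j\bQ_{v_j,y_j}$ and $\cQ=\sum Q_j$. For $i\ne j$ we have $|Q_iQ_j|\lesssim q$. Since $p>3$, it follows that
\begin{equation}\label{inter}
\mathcal I:=f(\cQ)-\sum f(Q_j)=O\Big(q\sum|Q_j|\Big),\qquad f'(\cQ)-\sum f'(Q_j)=O(q).
\end{equation}

\begin{lemma}\label{lemmod}
Under \eqref{hyp} there is a decomposition \eqref{dec} with $L_j\ge1/(2\delta)$ and
\begin{equation}\label{orth}
\Omega(\eps,\partial_y\bQ_j)=\Omega(\eps,\partial_v\bQ_j)=0 .
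\end{equation}
It satisfies $a\lesssim\delta^2$, $|\dot a|\lesssim1$ and
\begin{equation}\label{mod}
|\dot y_j-v_j|+|\dot v_j|\lesssim a,\qquad|\ddot y_j|+|\ddot v_j|\lesssim a^{3/4},
\end{equation}
\begin{equation}\label{force}
M\gamma_j^3\dot v_j=-\int\mathcal I\,\partial_xQ_j+O(w)+o(1)q .
\end{equation}
\end{lemma}

\begin{proof}
The decomposition comes from the implicit function theorem and \eqref{dP}, in the usual way. With $\mathbf r=\sum\big((\dot y_j-v_j)\partial_y\bQ_j+\dot v_j\partial_v\bQ_j\big)$, we have
\begin{equation}\label{eqeps}
\partial_t\eps_1=\eps_2-\mathbf r_1,\qquad\partial_t\eps_2=\partial_x^2\eps_1-\eps_1+f(\cQ+\eps_1)-f(\cQ)+\mathcal I-\mathbf r_2 .
\end{equation}
In the moving frame, the linearized generator at $\bQ_j$ is antisymmetric for $\Omega$. It maps $\partial_v\bQ_j$ to $\partial_y\bQ_j$, and $\partial_y\bQ_j$ to $0$. So the terms linear in $\eps$ cancel when we differentiate \eqref{orth}. For $\mathbf Z\in\{\partial_y\bQ_j,\partial_v\bQ_j\}$ we get
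\[
\Omega(\mathbf r,\mathbf Z)-\Omega\big(\eps,(\dot y_j-v_j)\partial_y\mathbf Z+\dot v_j\partial_v\mathbf Z\big)
=-\int\big(\mathcal I+f(\cQ+\eps_1)-f(\cQ)-f'(Q_j)\eps_1\big)\mathbf Z_1 .
\]
This is a linear system for $(\dot y-v,\dot v)$. By \eqref{dP}, its matrix is an $o(1)$ perturbation of a uniformly invertible one, and its entries have bounded time derivatives. The right side equals $-\int\mathcal I\mathbf Z_1+O(w+q^{3/4}w^{1/2})$. This gives \eqref{force} and the first bound in \eqref{mod}. Since $f\in C^3$, the time derivative of the right side is $O(a^{3/4})$, which gives the second bound. The bound on $\dot a$ follows from the local energy identity for \eqref{eqeps}.
\end{proof}

\subsection{The virial estimate}
The next lemma controls $w$ by the more localized quantity $\cN$. It is a version of the large scale virial estimate of \cite{KMM,KMMV}, and the treatment of the nonlinear term is theirs. We use a multiplier that decays at infinity, so that each soliton can be handled separately.

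\begin{lemma}\label{lemvir}
For every $C^1$ function $0<\theta\le1$ on a compact time interval,
\[
\int\theta w\,dt\lesssim_A\int\theta\,(\cN+\delta q)\,dt+\int\frac{\dot\theta^2}\theta\,dt+\delta^2 .
\]
\end{lemma}

\begin{proof}
Fix $j$, and put $z=x-y_j$, $v=v_j$, $\gamma=\gamma_j$ and $\varkappa=1/(2A\gamma^2)$. Let $\chi(z)$ be smooth and equal to $\sgn z$ for $|z|\ge1$. Set
\[
D\eps=\partial_x\eps_1+v\eps_2,\qquad \widetilde D\eps=D\eps-\tfrac12\varkappa\chi\eps_1 .
\]
Write $X\simeq X'$ if $X-X'=\dot J+O_A(\cN+\delta a)$, where $|J|\lesssim_A\int\rho\,\sn\lesssim\delta\sqrt w$.

We have $|f(\cQ+\eps_1)-f(\cQ)-f(\eps_1)|\lesssim|\cQ|^{p-1}|\eps_1|+|\cQ||\eps_1|^{p-1}$. Together with \eqref{inter} and \eqref{mod}, this shows that modulo $\simeq$ we may compute as if $\eps$ solved \eqref{nlkg}, $v$ were constant and $\dot y_j=v$. Integrals over $|z|\le1$ may be dropped as well.

Differentiate in time the three quantities $v\int\chi\rho^k|\eps_1|^r$, $\int\rho^k\eps_1\eps_2$ and $-2A\int\chi\rho\,(\mo-v\se)(\eps)$. For $k=1,2$ and $r\ge2$ we obtain
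\begin{gather}
r\int\chi\rho^k|\eps_1|^{r-2}\eps_1\widetilde D\eps\simeq\big(k-\tfrac r2\big)\varkappa\int\rho^k|\eps_1|^r,\label{v1}\\
\int\rho^k\big(2\Lambda(\eps)+(p-1)F(\eps_1)\big)\simeq-\tfrac12\gamma^2k^2\varkappa^2\int\rho^k\eps_1^2,\label{v2}\\
\int\rho\big((D\eps)^2+\gamma^{-2}\Lambda(\eps)\big)\simeq0 .\label{v3}
\end{gather}
In \eqref{v2} we used \eqref{v1} with $r=2$. By \eqref{v1} with $(k,r)=(1,2)$, we also have $\int\rho(\widetilde D\eps)^2\simeq\int\rho(D\eps)^2-\frac14\varkappa^2\int\rho\eps_1^2$. Hence \eqref{v2} and \eqref{v3} give
\begin{equation}\label{v4}
\int\rho(\widetilde D\eps)^2\simeq\frac{p-1}{2\gamma^2}\int\rho F(\eps_1).
\end{equation}
Now integrate these relations against $\theta$. Each $\simeq$ produces an error $O_A(\Err)$, where
\[
\Err=\int\theta(\cN+\delta a)+\int\dot\theta^2/\theta+\delta^2 .
\]
By \eqref{v1} with $(k,r)=(1,p+1)$ and the Cauchy-Schwarz inequality,
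\[
\iint\theta\rho|\eps_1|^{p+1}\lesssim_A\delta^{p-1}\iint\theta\rho(\widetilde D\eps)^2+\Err .
\]
Then \eqref{v4} gives $\iint\theta\rho(\widetilde D\eps)^2\lesssim_A\Err$. Next, \eqref{v1} with $(k,r)=(2,2)$ gives the same bound for $\iint\theta\rho^2\eps_1^2$, and hence for $\iint\theta\rho^2(D\eps)^2$. By \eqref{v2} with $k=2$, it also holds for $\iint\theta\rho^2(\eps_2^2-(\partial_x\eps_1)^2)$. Since $\sn\lesssim\eps_1^2+\eps_2^2-(\partial_x\eps_1)^2+2\gamma^2(D\eps)^2$, we conclude by summing over $j$ and absorbing the term $\delta w$.
\end{proof}

\subsection{The time scale}
Fix $t_\pm$ as in Proposition \ref{propmain}. Let $\tilde a=a$ on $(t_-,t_+)$ and $\tilde a=\delta$ elsewhere on $\R$. The function
\[
\tau_0(t)=\inf_{s\in\R}\big(\tilde a(s)^{-4}+|t-s|\big)
\]
is positive and $1$-Lipschitz. By Whitney's regularization, there is a smooth function $\tau$ comparable to $\tau_0$, with $|\dot\tau|\lesssim1$ and $|\ddot\tau|\lesssim1/\tau$. We set $\ell=4\log\tau$. By construction,
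\begin{equation}\label{tau}
a\lesssim\tau^{-1/4},\qquad\delta^{-4}\lesssim\tau(t)\lesssim\delta^{-4}+\dist(t,\{t_-,t_+\}).
\end{equation}

\begin{lemma}\label{lemtau}
We have $\int_{t_-}^{t_+}\tau^{-7/4}\lesssim\int_{t_-}^{t_+}a^2+o(1)$. For $t\ge t_-$ we have $|v_{j+1}-v_j|\lesssim\tau^{-1/8}L_j$.
\end{lemma}

\begin{proof}
Cover $(t_-,t_+)$ by consecutive unit intervals $U_n$, and let $a_n=\sup_{U_n}a$. Then
\[
\tau_0^{-7/4}\le\big(\delta^{-4}+\dist(t,\{t_\pm\})\big)^{-7/4}+\sum_n\big(a_n^{-4}+\dist(t,U_n)\big)^{-7/4}\qquad\text{on }(t_-,t_+).
\]
The integral of the right side is $O(\delta^3+\sum a_n^3)$. Since $a$ is Lipschitz, $a_n^3\lesssim\int_{U_n}a^2$.

For the second bound, let $h=\tau(t)^{1/8}\le t$. By \eqref{mod} and \eqref{tau},
\[
0<L_j(t\pm h)\le L_j(t)\pm h\,(v_{j+1}-v_j)(t)+C.\qedhere
\]
\end{proof}

Define a grid by $t_0=t_-$ and $t_{m+1}=t_m+\tau(t_m)^{1/20}$, and let $I_m=[t_{m-1},t_{m+1}]$. Let $\chi_m$ be the piecewise affine function which equals $1$ at $t_m$ and $0$ at the other grid points. Set
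\[
\Delta_mg=\frac{g(t_{m+1})-g(t_m)}{t_{m+1}-t_m}-\frac{g(t_m)-g(t_{m-1})}{t_m-t_{m-1}} .
\]
For smooth $g$, this equals $-\int\dot\chi_m\dot g=\int\chi_m\ddot g$.

\section{Cluster analysis}\label{seccl}

\subsection{Admissible partitions}
Let $\mu_j=M\gamma(v_j(t_-))$ and $\zeta_j=-\sum_{i\le j}\mu_iy_i$, with $\zeta_0=0$. We consider partitions $\Pi$ of $\{1,\dots,N\}$ into blocks $B=\{i,\dots,i'\}$ of consecutive indices. A gap $L_j$ is \emph{internal} if $j$ and $j+1$ lie in the same block, and \emph{external} otherwise. Let $B(j)$ be the block containing $j$. Set
\begin{gather*}
\mu_B=\sum_{j\in B}\mu_j,\qquad X_B=\frac1{|B|}\sum_{j\in B}y_j,\qquad d_B=y_{i'}-y_i,\qquad\cN_B=\sum_{j\in B}\cN_j,\\
\cT_\Pi=\sum_{B\in\Pi}\frac{\mu_B}2(\zeta_{i-1}+\zeta_{i'}).
\end{gather*}

\begin{lemma}\label{lemgraf}
There are constants $\lambda_1>\dots>\lambda_N\ge1$ and $r_1>\dots>r_N\ge3$ with the following property. Suppose that $\Pi$ has $n$ blocks and
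\[
\cT_\Pi+\lambda_n\ell\ge\max_{\Pi'}\big(\cT_{\Pi'}+\lambda_{|\Pi'|}\ell\big)-\ell .
\]
Then $d_B\le r_n\ell/3$ for all $B\in\Pi$, and all external gaps are at least $3r_n\ell$.
\end{lemma}

\begin{proof}
Split a block $B$ into $B'$ and $B''$ at the gap $L_j$. This increases $\cT$ by $\frac12\mu_{B'}\mu_{B''}$ times the distance between the $\mu$-weighted centers of $B'$ and $B''$. The increase therefore lies between $cL_j$ and $Cd_B$.

Comparing $\Pi$ with such refinements gives $d_B\le C_1\lambda_n\ell$, where $C_1\ge1$ does not depend on the $\lambda$'s. Comparing $\Pi$ with the partition obtained by merging across an external gap $L_j$ gives
\[
C(L_j+2C_1\lambda_n\ell)\ge(\lambda_{n-1}-\lambda_n-1)\ell .
\]
It suffices to take $r_n=3C_1\lambda_n$ and all the ratios $\lambda_{n-1}/\lambda_n$ large.
\end{proof}

We call $\Pi$ \emph{strictly admissible} if it satisfies the conclusion of the lemma. We call it \emph{admissible} if $d_B\le2r_n\ell/3$ for all $B$ and all external gaps are at least $2r_n\ell$. Write $r=r_n$. For admissible $\Pi$, the points $X_B\pm r\ell$ lie in the gaps or half-lines adjacent to $B$, at distance at least $\ell$ from every $y_j$. By Lemma \ref{lemtau}, a partition which is strictly admissible at $t_m$ is admissible throughout $I_m$.

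With $c$ from Lemma \ref{lemleak}, we now fix
\[
\beta=\min(c,1/200),\qquad A=8r_1/\beta .
\]
For the rest of this section, fix $m\ge1$ and a partition $\Pi$ which is strictly admissible at $t_m$. Unless the argument $t$ is shown, $\tau$, $\ell$ and $d_B$ are evaluated at $t_m$. Let $T=\tau^{1/20}$, and let $v_B$ be the average of the $v_j$ over $B$. Define
\[
k(t)=\sum_j(v_j-v_{B(j)})^2,\qquad\cE_m=\int_{I_m}\big(\tau^{-\beta}a+\tau^{-7/4}\big)dt,\qquad\cE_m'=\cE_m+\tau^{-\beta}\int_{I_m}k\,dt .
\]

\subsection{The pressure outside a cluster}
Fix $B\in\Pi$. Let $\bar X$ be the affine function which agrees with $X_B$ at $t_{m-1}$ and $t_m$. In this subsection $v$ denotes its slope, $\gamma=\gamma(v)$ and $z=x-\bar X(t)$. Define
\[
\Sigma_B^\pm=\iint\chi_m(t)\,\varphi(z\mp r\ell)\,S_v(u)\,dx\,dt .
\]

\begin{lemma}\label{lempress}
We have
\begin{gather}
\Sigma_B^++\Sigma_B^-\ge c\big(|\Sigma_B^+|+|\Sigma_B^-|\big)+c(1+d_B)^{-b}\int\chi_m\cN_B\,dt-C\cE_m,\label{press}\\
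|\Delta_mX_B|\lesssim|\Sigma_B^+|+|\Sigma_B^-|+\cE_m' .\label{accel}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: a linear equation.} Let $z_j=y_j(t_m)-\bar X(t_m)$. By \eqref{mod}, \eqref{tau} and Lemma \ref{lemtau},
\begin{equation}\label{frozen}
\ell\,|v_j-v|+|y_j-\bar X-z_j|\lesssim1/T\qquad\text{on }I_m,\text{ for }j\in B .
\end{equation}
On $\mathcal Z=\{|z|\le r\ell+3\}$, the weight in $w$ is at least $c\,e^{-2r_1\ell/A}=c\tau^{-\beta}$. Hence
\[
\int_{\mathcal Z}\sn\,dx\lesssim\bar a:=\tau^\beta a\lesssim\tau^{-1/5}.
\]
The solitons outside $B$ are $O(\tau^{-3})$ on $\mathcal Z$. Let $\mathcal V(s)=\sum_{j\in B}V(s-\gamma z_j)$. Then \eqref{inter}, \eqref{mod}, \eqref{eqeps} and \eqref{frozen} give
\[
\big\|(\Box+1+\mathcal V(\gamma z))\eps_1\big\|_{L^2(\mathcal Z)}\lesssim a^{3/4}+\bar a+\bar a^{1/2}/T\lesssim\bar a^{1/2}/T .
\]
Choose $\vartheta\in C_c^\infty(I_m)$ with
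\[
0\le\vartheta\le1,\qquad|\vartheta^2-\chi_m|\lesssim T^{-1/4},\qquad|\dot\vartheta|+|\ddot\vartheta|\lesssim T^{-1/2}.
\]
For instance, mollify $(\chi_m-4T^{-1/2})_+^{1/2}$ at scale $T^{1/2}$. Then $\psi=\vartheta\eps_1$ satisfies
\begin{equation}\label{source}
\iint_{\mathcal Z}\big|(\Box+1+\mathcal V(\gamma z))\psi\big|^2\lesssim T^{-1}\int_{I_m}\bar a .
\end{equation}

\emph{Step 2: Fourier transform.} Take the Fourier transform of $\psi$ in $t$ at fixed $z$, and write it as $e^{-i\omega v\gamma^2z}h_\omega(\gamma z)$. Then
\[
\gamma(\psi_t+v\psi_x),\qquad\gamma(\psi_x+v\psi_t),\qquad\Box\psi
\]
correspond to $i\gamma\omega h_\omega$, $h_\omega'$ and $-h_\omega''-\gamma^2\omega^2h_\omega$, respectively. For $|z'|\le1$ and almost every $\omega$, apply Lemma \ref{lemleak} with $s_j=\gamma z_j$ and $s_\pm=\gamma(z'\pm r\ell)$. Then integrate against $\varphi(z')\,dz'\,d\omega$.

We first bound the errors. We have $|J|\lesssim\ell$, $L\ge\ell-2$ and $\int\|h_\omega\|_\lambda^2\,d\omega\lesssim\int_{I_m}\bar a$. By \eqref{source}, $\Err_1$ contributes $O(\ell^4T^{-1/2}\int_{I_m}\bar a)$.

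For the second part of $\Err_2$, use $\vartheta\,\Omega(\eps,\partial_v\bQ_j)=0$. In this identity replace $\vartheta\eps$ by $(\psi,\psi_t)$, replace $(v_j,y_j)$ by $(v,\bar X+z_j)$, and restrict the integral to $\gamma z\in J$. This costs $O(T^{-1/2}\bar a^{1/2})$. After an integration by parts in $z$, whose boundary terms obey the same bound, the Fourier transform of the resulting expression is $\int_Jh_\omega\Theta_{\omega,v}(\cdot-s_j)$, up to a factor of modulus $1/\gamma$. So $\Err_2$ contributes $O((e^{-c\ell}+T^{-1})\int_{I_m}\bar a)$. Both contributions are $O(\cE_m)$.

We now identify the main terms. The quadratic part of $2\gamma^2S_v(\psi)$ is
\[
\gamma^2(\psi_t+v\psi_x)^2+\gamma^2(\psi_x+v\psi_t)^2-\psi^2 .
\]
By Plancherel's theorem, its time integral at fixed $z$ is the integral in $\omega$ of the function $S$ of Lemma \ref{lemleak}. Where $|z\mp r\ell|\le1$, all solitons and their derivatives are $O(\tau^{-3})$. Therefore
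\[
\iint\varphi(z')S(s_\pm)\,dz'd\omega=2\gamma^2\Sigma_B^\pm+O\Big(\int_{I_m}\big(T^{-1/4}\bar a+\tau^{-3}\big)\Big)=2\gamma^2\Sigma_B^\pm+O(\cE_m).
\]
In the same way, using \eqref{frozen}, $\int\cN(h_\omega)\,d\omega\ge c\int\chi_m\cN_B-C\cE_m$. This proves \eqref{press}.

\emph{Step 3: momentum balance.} Let $\phi$ be compactly supported, with $\phi'=\varphi(\cdot+r\ell)-\varphi(\cdot-r\ell)$. Put $\mathcal P(t)=\int\phi(z)(\mo-v\se)\,dx$. By \eqref{flux}, $-\int\dot\chi_m\mathcal P=\Sigma_B^--\Sigma_B^+$.

Insert \eqref{dec} in $\mathcal P$. The terms linear in $\eps$ vanish up to tails, by \eqref{dP} and \eqref{orth}. Thus
\begin{align*}
\mathcal P&=\sum_{j\in B}M\gamma_j(v_j-v)+O(\ell\bar a+\tau^{-3})\\
&=M\gamma|B|(\dot X_B-v)+O\big(\ell\bar a+\tau^{-3}+k+(v_B-v)^2\big).
\end{align*}
Here $(v_B-v)^2\lesssim(\int_{I_m}a)^2\lesssim T\tau^{-1/4}\int_{I_m}a$. Since $|\dot\chi_m|\lesssim1/T$ and $\int\dot\chi_m=0$, we obtain \eqref{accel}.
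\end{proof}

\subsection{The motion inside a cluster}
The outer pressure does not detect the forces between the solitons of a block. To recover them, set
\[
U_\Pi=\sum_{L_j\text{ internal}}\sigma_j\sigma_{j+1}\sum_{i\in B(j),\ i\le j}(y_i-X_{B(j)}),\qquad K_\Pi=\sum_j(y_j-X_{B(j)})^2 ,
\]
and $H_\Pi(t)=\ell(t)^{-b-1}U_\Pi(t)+\ell(t)^{-b-3}K_\Pi(t)$.

\begin{lemma}\label{lemint}
We have
\[
\Delta_mH_\Pi\ge\ell^{-b-1}\int\chi_m(cq-Cw)\,dt+c\,\ell^{-b-3}\int_{I_m}k\,dt-C\cE_m .
\]
\end{lemma}

\begin{proof}
We first compute the force in \eqref{force}. It is the Toda force familiar from \cite{JKL,JL}. Let $Q(x)\sim c_Qe^{-|x|}$ at infinity, so that $\int Q^pe^x\,dx=2c_Q$.

By \eqref{inter}, the region $|x-y_j|>R$ contributes $O(e^{-R}q)$. In the region $|x-y_j|\le R$ we have $\mathcal I=f'(Q_j)\sum_{i\neq j}Q_i+O_R(q^2)$. There the solitons outside $B(j)$ are $O(\tau^{-3})$, and those in $B(j)$ which are not adjacent to $j$ are $o(1)q$. For internal gaps, Lemma \ref{lemtau} gives $|\gamma_{j+1}-\gamma_j|L_j=o(1)$. Therefore, on $I_m$,
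\[
M\gamma_j^3\dot v_j=2c_Q^2\big(\sigma_j\sigma_{j+1}q_j-\sigma_{j-1}\sigma_jq_{j-1}\big)+O(w+\tau^{-3})+o(1)q,
\]
where only internal gaps are kept in the first term. The inner sums in $U_\Pi$ now telescope. Since $\Delta_my_j=\int\chi_m\dot v_j+O(T^{-1}\int_{I_m}a)$, and $q_j\le\tau^{-3}$ for external gaps,
\[
\Delta_mU_\Pi\ge\int\chi_m(cq-Cw)-C\cE_m .
\]

Next, $\dot K_\Pi=2\sum(y_j-X_{B(j)})(v_j-v_{B(j)})+O(\ell a)$, and the derivative of the first term is $2k+O(\ell a)$. Hence
\[
\Delta_mK_\Pi\ge\int\chi_m(2k-C\ell a)-C\cE_m .
\]
The oscillation of $\sqrt k$ on $I_m$ is $O(\int_{I_m}a)$, so $\int_{I_m}k\lesssim\int\chi_mk+\cE_m$.

It remains to account for the time dependence of the two powers of $\ell(t)$. It changes $\ddot H_\Pi$ by at most a constant times
\[
\ell^2\tau^{-2}+\ell\tau^{-1}(\sqrt k+a)+T\tau^{-1}(k+\ell a^{3/4})\lesssim\tau^{-\beta}(a+k)+\tau^{-7/4}.
\]
We add the estimates, and use that $\ell$ is large and $\tau^{-\beta}\ll\ell^{-b-3}$.
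\end{proof}

\section{The convex functional}\label{secconv}

\subsection{Construction}
Let $\bar\Phi=\varphi*_x\Phi$ and $\Phi_j=\bar\Phi-(\mu_1+\dots+\mu_j)x$. For $\xi\in\R^N$ with $|\xi|\le c_0$ and a partition $\Pi$ with $n$ blocks, define
\begin{multline*}
G_\Pi(t)=\sum_{B=\{i,\dots,i'\}}\frac{\mu_B}2\Big(\Phi_{i-1}\big(t,X_B-r_n\ell(t)\big)+\Phi_{i'}\big(t,X_B+r_n\ell(t)\big)\Big)\\
+\lambda_n\ell(t)+\sum_j\xi_jX_{B(j)}+H_\Pi .
\end{multline*}
Let $G(t)$ be the maximum of $G_\Pi(t)$ over the partitions admissible at time $t$. Let $\Pi_m$ be a maximizer at $t_m$.

To describe $G$, put $\mathcal R=\bar\Phi-\sum\mu_i(x-y_i)_+$. Then $\Phi_j=\mathcal R+\zeta_j$ for $y_j\le x\le y_{j+1}$, where $y_0=-\infty$ and $y_{N+1}=\infty$. On the windows $I_m$ which meet $[t_-,t_+)$ we have $|v-v(t_-)|\le2c_1$. By \eqref{dec} and $\delta\ll c_1$,
\begin{equation}\label{Rx}
|\partial_x\mathcal R|\lesssim c_1+\sum_ie^{-|x-y_i|}.
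\end{equation}
Hence, if $c_0,c_1,\delta$ are small, every admissible $\Pi$ satisfies
\[
\Big|G_\Pi-\cT_\Pi-\lambda_{|\Pi|}\ell-\sum_j\mu_j\mathcal R(t,y_j)-\xi\cdot y\Big|\le C(c_0+c_1)\ell+C\le\ell/2 .
\]
By Lemma \ref{lemgraf}, a maximizer of $\cT_\Pi+\lambda_{|\Pi|}\ell$ is admissible. Comparing $\Pi_m$ with it, we see that $\Pi_m$ satisfies the hypothesis of that lemma. So $\Pi_m$ is strictly admissible at $t_m$.

For admissible $\Pi$, the number $\cT_\Pi$ differs by $O(\ell)$ from its value for the partition into singletons. Thus
\begin{equation}\label{G0}
G=G_0+\xi\cdot y+O(\ell),\qquad G_0=\sum_j\frac{\mu_j}2(\Phi_{j-1}+\Phi_j)(t,y_j).
\end{equation}

\begin{lemma}\label{lemconv}
If $c_0,c_1,\delta$ are small, then for $t_-<t_m<t_+$,
\[
\Delta_mG\ge\int\chi_m\Big(c\sum_{B\in\Pi_m}(1+d_B)^{-b}\cN_B+\ell^{-b-1}(cq-Cw)\Big)dt-C\cE_m .
\]
\end{lemma}

\begin{proof}
The partition $\Pi=\Pi_m$ is admissible at $t_{m\pm1}$, so $\Delta_mG\ge\Delta_mG_\Pi$.

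Consider one of the terms $\Phi_j(t,X_B\pm r\ell(t))$. Replace the path by the straight line which agrees with it at $t_{m-1}$ and $t_m$. By \eqref{Rx}, this changes $\Delta_m$ by $O(c_1|\Delta_mX_B|+|\Delta_m\ell|)$, and $|\Delta_m\ell|\lesssim T\tau^{-2}\lesssim\cE_m$. Along the line we compute $\Delta_m$ by \eqref{flux}. The line differs from $\bar X\pm r\ell(t_m)$ by $O(T/\tau)$, both in position and in slope. So the result is $\Sigma_B^\pm+O(\cE_m)$. Therefore
\[
\Delta_mG_\Pi\ge\sum_B\Big(\frac{\mu_B}2(\Sigma_B^++\Sigma_B^-)-C(c_0+c_1)|\Delta_mX_B|\Big)+\Delta_mH_\Pi-C\cE_m .
\]
Now apply Lemmas \ref{lempress} and \ref{lemint}. For $c_0,c_1$ small, the terms $|\Sigma_B^\pm|$ from \eqref{accel} are absorbed by \eqref{press}. The term with $k$ in $\cE_m'$ is absorbed by Lemma \ref{lemint}.
\end{proof}

\subsection{Proof of Proposition \ref{propmain}}
\emph{Step 1: summation.} Let $t_+<\infty$ and $\theta=\ell(t)^{-b-1}$. Sum Lemma \ref{lemconv} over $m$. The functions $\chi_m$ add up to $1$, except on the first and last steps of the grid. These steps have length $O(\delta^{-1/5})$ and contribute $o(1)$. Since $d_B\lesssim\ell$,
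\[
\sum_m\Delta_mG\ge\int_{t_-}^{t_+}\Big(\theta\,(c\ell\cN+cq-Cw)-C\tau^{-\beta}a-C\tau^{-7/4}\Big)dt-o(1).
\]
Apply Lemma \ref{lemvir}, noting that $\dot\theta^2/\theta\lesssim\tau^{-2}$ and that $\ell\gtrsim|\log\delta|$ is large compared with the constants depending on $A$. Then apply Lemma \ref{lemtau}. By \eqref{tau}, $\tau^{-\beta}a+a^2=o(1)\,\theta a$. We arrive at
\begin{equation}\label{sum}
\sum_m\Delta_mG\ge c\int_{t_-}^{t_+}\theta a\,dt-o(1).
\end{equation}

\emph{Step 2: the boundary terms.} The left side of \eqref{sum} is the last slope of $G$ minus the first one. Write $[g]=g(t_+)-g(t_-)$, $E_i=M\gamma_i$ and $P_i=M\gamma_iv_i$. By \eqref{dec} and the evenness of $\varphi$ and $Q$,
\[
\dot G_0=\sum_{i,j}\frac{1+\sgn(j-i)}2\,\mu_j\big((E_i-\mu_i)v_j-P_i\big)+O(\delta).
\]
Conservation of energy and momentum gives $\sum[E_i]=O(\delta)$ and $\sum[P_i]=O(\delta)$. Hence
\begin{align*}
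[\dot G_0]&=\frac12\sum_{i,j}\sgn(j-i)\big(P_j(t_-)[E_i]-E_j(t_-)[P_i]\big)+O(c_1^2+\delta)\\
&=\tfrac12[\mathcal B]+O(c_1^2+\delta),
\end{align*}
because $\mathcal B=\sum_{i,j}\sgn(j-i)E_iP_j$. On the first and last steps, $v$ varies by $o(1)$ and $\ell\tau^{-1/20}=o(1)$. So \eqref{G0} and \eqref{sum} give
\begin{equation}\label{final}
c\int_{t_-}^{t_+}\theta a\,dt\le\tfrac12[\mathcal B]+\xi\cdot[v]+Cc_1^2+o(1).
\end{equation}
Part (1) follows by taking $\xi=-c_0[v]/c_1$, since $c_1\ll c_0$.

\emph{Step 3: the infinite interval.} In the setting of part (2), \eqref{final} holds for every finite endpoint, with a bounded right side. Since $\ell\lesssim|\log a|$ by \eqref{tau}, the integral in part (2) is finite. In particular $a\to0$.

Now use the time scale defined with $t_+=\infty$. It tends to infinity, and up to a constant it dominates those defined with finite endpoints. So $\int\theta a<\infty$ for this time scale too, and $\sum\cE_m<\infty$ by Lemma \ref{lemtau}. By Lemma \ref{lemconv}, the negative parts of $\Delta_mG$ are summable. The slopes of $G$ on the grid are bounded by \eqref{G0}. Hence they converge, and
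\begin{equation}\label{gain}
\sum_m\sum_{B\in\Pi_m}(1+d_B)^{-b}\int\chi_m\cN_B\,dt<\infty .
\end{equation}
Subtract the slopes for $\xi=0$ from those for a general $\xi$. By \eqref{G0}, the slopes of $\xi\cdot y$ converge. On $[t_m,t_{m+1}]$, the velocity $v(t)$ differs from the slope of $y$ by $O(\tau^{-1/5})$. Thus $v(t)$ converges.

Finally, suppose that $v_j^+$ differs from the other limits. Then the gaps adjacent to $j$ grow linearly, while $\ell\lesssim\log t$. So $\{j\}\in\Pi_m$ for large $m$, and \eqref{gain} gives $\cN_j\in L^1$. \qed

\section{Radiation analysis}

In this section we assume \eqref{H2}.

\subsection{Positivity of the pressure along a ray}
Let $|c|\le\bar c<1$, $\nu\in\{\frac12,\frac23\}$, $R_0\ge1$ and $t_*,x_0\in\R$. Let $\kappa\in C_c^\infty(\R)$ satisfy $0\le\kappa\le1$ and $|\dot\kappa|\le1$. Set
\begin{gather*}
\langle t\rangle=\big(R_0^2+(t-t_*)^2\big)^{1/2},\qquad R=\langle t\rangle^\nu,\qquad s=\frac{x-x_0-ct}R,\\
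\varrho=\kappa^2R^{-1}\varphi(s),\qquad D=\partial_x+c\partial_t .
\end{gather*}
The function $\Psi(t)=\int\varphi(s)\,\Phi(t,x_0+ct+Rs)\,ds$ satisfies
\begin{equation}\label{Psi}
\ddot\Psi=\int R^{-1}\varphi(s)\,S_{c+\dot Rs}(u)\,dx+O(\langle t\rangle^{\nu-2}).
\end{equation}
The next lemma is a Morawetz estimate in the spirit of Nakanishi \cite{Na}. For $f=|u|^p$, a shift by half a period plays the role of a normal form \cite{Sh}.

\begin{lemma}\label{lemmor}
Let $\mathcal U$ be the $10\gamma(\bar c)$-neighborhood of $\operatorname{supp}\varrho$, and let $I$ be its projection on the time axis. Suppose that on $\mathcal U$:
\begin{itemize}
\item $\Box h+h=f(h)+g$ and $|h|\lesssim\delta$;
\item the $H^1\times L^2$ norm of $(h,h_t)$ on each time slice is at most $E_0$;
\item $\int h^2\,dx\lesssim1$ along almost every segment in the direction of $D$.
\end{itemize}
If $\delta$ is small, independently of $\bar c$ and $E_0$, then
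\[
\iint\varrho\,S_{c+\dot Rs}(h)\ge\frac14\iint\varrho(Dh)^2-C_{\bar c,E_0}\int_I\Big(\langle t\rangle^{\nu-2}+\frac{|\dot\kappa|+|\ddot\kappa|+\|g\|_{L^2}}R\Big)dt .
\]
\end{lemma}

\begin{proof}
Write $\Err$ for any quantity bounded by the last term, and put $\mathcal D=\iint\varrho(Dh)^2$. Note that $R^{-3}$, $\dot R^2/R$ and $1/(R\langle t\rangle)$ are all $O(\langle t\rangle^{\nu-2})$. We have
\[
\Lambda(h)=\tfrac14\Box(h^2)-\tfrac{p-1}2F(h)-\tfrac12hg .
\]
Insert this in \eqref{Sc} and integrate $\Box$ by parts. With $\gamma=\gamma(c)$, and using $|\dot R||h|^{p+1}\le\dot R^2h^2+|h|^{2p}$, we get
\begin{equation}\label{m1}
\iint\varrho\,S_{c+\dot Rs}(h)\ge\tfrac12\mathcal D-\frac{p-1}{2\gamma^2}\iint\varrho F(h)-C\iint\varrho|h|^{2p}-\Err .
\end{equation}
Along a segment in the direction of $D$, with $L^2$ norms on the right,
\[
\|\sqrt\varrho\,h^2\|_{L^\infty}\le\big(2\|\sqrt\varrho\,Dh\|+\|hD\sqrt\varrho\|\big)\|h\| .
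\]
Square this, multiply by $\|h\|^2\lesssim1$, and integrate over the segments. The result is
\begin{equation}\label{m2}
\iint\varrho h^6\lesssim\mathcal D+\Err .
\end{equation}
Since $2p>6$, this controls the term $|h|^{2p}$ in \eqref{m1} with a small factor. If $p>5$, it also controls $F(h)$, and we are done.

It remains to treat $f=|u|^p$, for which $F$ is odd. Let $Z=\gamma D$ and $h^r=h(t+\gamma r,x+\gamma cr)$. Since $\Box=\gamma^2(\partial_t+c\partial_x)^2-Z^2$,
\[
h+h^\pi=\int_0^\pi\sin r\,\big(Z^2h+f(h)+g\big)^r\,dr .
\]
Also $F(h)+F(h^\pi)=(h+h^\pi)\Gamma$, where $\Gamma=\int_0^1f(\theta h-(1-\theta)h^\pi)\,d\theta$ satisfies
\[
|\Gamma|\lesssim|h|^p+|h^\pi|^p,\qquad|Z\Gamma|\lesssim\delta^{p-1}\big(|Zh|+|Zh^\pi|\big).
\]
We have $|(\partial_t+c\partial_x)\varrho|\lesssim(\langle t\rangle^{-1}+|\dot\kappa|)/R$. So in an integral against an energy density, $\varrho$ may be replaced by $\varrho^r$, for $|r|\le\pi$, at the cost of $\Err$. In particular,
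\[
2\iint\varrho F(h)=\iint\varrho\,(h+h^\pi)\,\Gamma+\Err .
\]
Insert the formula for $h+h^\pi$ and integrate one $Z$ by parts. When the derivative falls on the weight, use $|Z\varrho|=2\sqrt\varrho\,|Z\sqrt\varrho|$ and the Cauchy-Schwarz inequality. This gives
\[
\gamma^{-2}\Big|\iint\varrho F(h)\Big|\lesssim\delta^{p-1}\mathcal D+\iint\varrho|h|^{2p}+\Err,
\]
with an implicit constant independent of $c$. Together with \eqref{m1} and \eqref{m2}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Suppose that $|\eps_1(t_n,x_n)|$ is bounded below along a sequence with $t_n\to\infty$. In this proof, $o(1)$ refers to the limit being taken.

\emph{Step 1: $\limsup|x_n|/t_n<1$.} Otherwise we may assume, by reflection, that $\xi_n=x_n-t_n-1\ge-o(t_n)$. Far to the right of the solitons, $W(u)\ge u^2/4$. In that region $\int_{t+\xi}^\infty\se$ and $\int_{t+\xi}^\infty(\se-\mo)$ are nonincreasing in $t$, since their derivatives are $-(\se-\mo)$ and $-(u_t+u_x)^2$. Hence there is $\eta>0$ such that
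\[
\int_{t+\xi_n}^\infty(\se-\mo)\ge2\eta\qquad\text{for }t_n/2\le t\le t_n .
\]
There is also a fixed $\xi_*$ such that $\int_{t+\xi_*}^\infty(\se-\mo)\le\eta$ for all $t\ge0$. In particular $\xi_n<\xi_*$. Let $\psi(x)=\min((x-\xi_n)_+,\xi_*-\xi_n)$. Then $\int\psi(x-t)\,\se\,dx=o(t_n)$, while its derivative is at most $-\eta$ on $[t_n/2,t_n]$. This is impossible.

So we may assume that $c_n=x_n/t_n\to c_\infty$, with $|c_n|\le\bar c<1$.

\emph{Step 2: convexity along rays.} We check that Lemma \ref{lemmor} applies to $h=\eps_1$. By \eqref{mod} and \eqref{eqeps}, $\|g\|_{L^2}\lesssim a^{1/2}$. The integral of $\se-c\mo$ along a segment in the direction of $D$ is an increment of $\Phi_x$, so it is bounded. Moreover,
\[
\se-c\mo\ge W(u)\ge\tfrac18\eps_1^2-C\sum|Q_j|,
\]
and the segment crosses each soliton transversally. This gives the third hypothesis, uniformly in $c$.

Up to an error $O(a^{1/2})$ in $L^1_x$, the pressure of $u$ is the pressure of $\eps_1$ plus the nonnegative pressures of the solitons. Take $\nu=\frac23$ and $x_0=0$. Then $1/R$ is bounded in $L^{5/3}$, and $a^{1/2}\in L^{5/2}$ by Proposition \ref{propmain}. So $\int_Ia^{1/2}/R\to0$ as $\inf I\to\infty$.

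Let $\vartheta$ increase smoothly from $0$ on $(-\infty,1]$ to $\pi/2$ on $[2,\infty)$. For $T_2\ge2T_1$, take $\kappa=\sin\vartheta(t/T_1)\cos\vartheta(t/T_2)$. Define
\[
\mathcal A(T,c)=T^{-2}\int(\cos^2\vartheta)''(t/T)\,\Phi(t,ct)\,dt .
\]
This function is bounded, and Lipschitz in $c$, uniformly for $T\ge1$. We have $\kappa^2=\cos^2\vartheta(t/T_2)-\cos^2\vartheta(t/T_1)$ and $\Psi=\Phi(t,ct)+O(R)$. Integrate \eqref{Psi} against $\kappa^2$. For $R_0$ fixed, $0\le t_*\le4T_1$ and $T_1\to\infty$, we obtain
\begin{equation}\label{ray}
\mathcal A(T_2,c)-\mathcal A(T_1,c)\ge\frac14\iint\varrho(D\eps_1)^2-C_{\bar c}\int_I\langle t\rangle^{-4/3}dt-o(1).
\end{equation}
With $t_*=0$ and $R_0=1$, this shows that $\mathcal A(T,c)$ converges as $T\to\infty$. By the Lipschitz bound, the convergence is uniform for $|c|\le\bar c$.

Now take $c=c_n$, $t_*=t_n$, $T_1=t_n/4$ and $T_2=2t_n$. The left side of \eqref{ray} then tends to zero. Along a subsequence, $\eps_1(t_n+t,x_n+x)$ converges locally uniformly, and weakly in $H^1_{\rm loc}$, to a solution $U\ne0$ of \eqref{nlkg} on $\R^2$ with energy norm $O(\delta)$. Pass to the limit in \eqref{ray}, and choose $R_0^{2/3}$ to be a large multiple of $T$. We get
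\[
\iint_{|t|+|x|\le T}(U_x+c_\infty U_t)^2\lesssim_{\bar c}T^{1/2}\qquad\text{for all }T\ge1 .
\]

\emph{Step 3: rigidity.} Replace $U$ by its Lorentz transform, so that $c_\infty$ becomes $0$. By the flux bound used in Step 2, the new solution has finite energy, and $\|U(t)\|_{L^2\cap L^\infty}\lesssim\delta$. From now on, constants may depend on $U$, and $\Phi,\Psi$ refer to $U$. The energy in $|x|\ge|t|+L$ tends to zero as $L\to\infty$, uniformly in $t$. So Step 2 gives
\[
\int_{-T}^T\|U_x\|_{L^2}^2\,dt=o(T).
\]

Apply \eqref{Psi} and Lemma \ref{lemmor} to $U$, with $c=x_0=t_*=0$, $\nu=\frac12$ and $\kappa=\cos\vartheta(|t|/T)$. Since $|\dot\Psi|\lesssim\|U_x\|_{L^2}+|\dot R|$, we have $\int\kappa^2\ddot\Psi\to0$ as $T\to\infty$. Hence
\[
\iint R^{-1}\varphi(x/R)\,U_x^2\lesssim R_0^{-1/2}.
\]
Multiply by $R_0^{1/2}$ and let $R_0\to\infty$. By Fatou's lemma, $U_x\in L^2(\R^2)$.

It follows that $\int_0^t\|U_x\|_{L^2}=o(\sqrt t)$. Since $\partial_t\se=\partial_x(U_tU_x)$, the energy in $|x|\ge\sqrt t$ tends to zero. Using $\|U\|_{L^\infty}^2\le\|U\|_{L^2}\|U_x\|_{L^2}$, we deduce
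\[
\|U(t)\|_{L^2}^2\lesssim t\,\|U_x(t)\|_{L^2}^2+o(1).
\]
Because $U_x\in L^2(\R^2)$, there are unit time intervals, tending to infinity, on which $\int t\|U_x\|_{L^2}^2\,dt\to0$. On these intervals $\int\|U\|_{H^1}^2\,dt\to0$. Test the identity
\[
\tfrac12\partial_t^2\|U\|_{L^2}^2=\|U_t\|_{L^2}^2-\|U\|_{H^1}^2+\int Uf(U)
\]
against a bump function. We find that $\int\|U_t\|_{L^2}^2\,dt\to0$ on the middle thirds of the intervals. So $U$ has zero energy. Being small, it vanishes, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thmC}}
We follow the scheme of Martel, Merle and Tsai \cite{MMT}, in the relativistic form given by Yuan \cite{Yu}, with the shooting argument of \cite{CMM}. Lemma \ref{lemmor} replaces the sign condition on $f$ in \cite{Yu}. Here $o(1)$ tends to zero with $\eta_0$, for fixed $\eta$.

As long as the solution is close to a sum of solitons, decompose it as in Lemma \ref{lemmod}. Let
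\[
\alpha_j^\pm=\Omega(\eps,\mathbf Y^\mp_{v_j,y_j})\big/\Omega(\mathbf Y^\pm_{v_j,y_j},\mathbf Y^\mp_{v_j,y_j}).
\]
The computation of Lemma \ref{lemmod} gives
\begin{equation}\label{modes}
\dot\alpha_j^\pm=\pm(\nu_0/\gamma_j)\alpha_j^\pm+O(\|\eps\|^2+q).
\end{equation}
The map $\alpha\mapsto\alpha^+(0)$ is $C^1$-close to the identity. So we may parametrize the data by $\alpha^+(0)$ in the closed ball of radius $\eta$.

Consider an interval $[0,t]$ on which $|\alpha^+|\le\eta$ and $\|\eps\|+|v-v^0|\le C_*\eta$, where $C_*$ is large and $\eta\ll C_*^{-3}$. On this interval the gaps grow linearly, and $|\alpha^-|\lesssim\eta$ by \eqref{modes}. With $\gamma_j^0=\gamma(v_j^0)$, let
\[
\pi_j=\gamma^0_{j+1}v^0_{j+1}-\gamma^0_jv^0_j>0,\qquad\hat c_j=(\gamma^0_{j+1}-\gamma^0_j)/\pi_j\in(v_j^0,v_{j+1}^0).
\]
Take the ray of velocity $\hat c_j$ from the midpoint of $[y^0_j,y^0_{j+1}]$, with $\nu=\frac23$, $t_*=0$ and $R_0=1/\eta_0$. Let $\psi_j=\int_{-\infty}^s\varphi$ and $J_j=\int\psi_j(\mo-\hat c_j\se)\,dx$. Then $J_j$ differs from $\dot\Psi$ by a constant plus $O(\dot R)$, and $|\ddot\Psi|\lesssim1/R$.

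The solitons stay far from the support of $\varrho$. So Lemma \ref{lemmor} applies to $h=u$ with $g=0$, and with $\kappa=1$ except within a bounded distance of $0$ and $t$. It gives $J_j(t)\ge J_j(0)-o(1)$. With $\psi_0=1$ and $\psi_N=0$, the functional
\[
\mathcal H=\sum_j\gamma_j^0\int(\psi_{j-1}-\psi_j)(\se-v_j^0\mo)\,dx=\gamma_1^0(E-v_1^0P)-\sum_j\pi_jJ_j
\]
therefore satisfies $\mathcal H(t)\le\mathcal H(0)+o(1)$.

Now expand $\mathcal H$ in $\eps$. The solitons contribute $M\sum\gamma_j^0\gamma_j(1-v_j^0v_j)+o(1)$, and the excess of this sum over $NM$ is comparable to $|v-v^0|^2$. The linear terms are $o(1)$, by \eqref{dP} and \eqref{orth}.

For the quadratic terms we use a result of \cite{CMu}, also recalled in \cite{Yu}: the Hessian of $E-vP$ at $\bQ_{v,y}$ is coercive up to the squares of $\alpha^\pm$ and of the $L^2$ product with $\partial_y\bQ_{v,y}$. The Hessian and $\alpha^\pm$ do not change when a multiple of $\partial_y\bQ_{v,y}$ is added to $\eps$. By \eqref{dP}, the last product may therefore be replaced by $\Omega(\eps,\partial_v\bQ_{v,y})$, which vanishes. The cutoffs $\psi_j$ vary slowly, so this coercivity localizes. We obtain
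\[
\|\eps\|^2+|v-v^0|^2\lesssim\mathcal H(0)-NM+|\alpha^+|^2+|\alpha^-|^2+o(1)\lesssim\eta^2,
\]
with a constant independent of $C_*$.

For $C_*$ large, the solution can thus leave the bootstrap region only through $|\alpha^+|=\eta$, and by \eqref{modes} it does so transversally. If every solution left, the exit value of $\alpha^+$ would define a continuous retraction of the ball onto its boundary. This is impossible, so some solution stays for all time. It satisfies \eqref{hyp} when $\eta$ is small, and Theorems \ref{thmA} and \ref{thmB} apply. \qed

\end{document}
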